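# Coding the second and fourth Turing jumps with Hindman's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a computable instance of Hindman's theorem all of whose solutions compute $\emptyset''$, and a computable 2-coloring with no $\Sigma^0_5$ solution. We also show that the iterated Hindman theorem and the Auslander–Ellis theorem code $\emptyset^{(4)}$ in one application. The best previous bounds for Hindman's theorem were $\emptyset'$ and $\Pi^0_3$. As a consequence, some computable coloring has no computable full-match, which answers an open question about Towsner's proof of Hindman's theorem.

## 1. Introduction

Hindman's theorem [Hi] says that for every finite coloring of the positive integers there is an infinite set $Y$ such that $\mathrm{FS}(Y)$, the set of nonempty sums of distinct elements of $Y$, is monochromatic.

We mostly use the equivalent form for unions. Let $\mathrm{FIN}$ be the set of nonempty finite subsets of $\mathbb N$, and write $a<b$ if $\max a<\min b$. A *block sequence* is an infinite set $H=\{h_0<h_1<\cdots\}\subseteq\mathrm{FIN}$, and $\mathrm{FU}(H)$ is the set of its nonempty finite unions. We call $H$ a *solution* to a coloring of $\mathrm{FIN}$ if $\mathrm{FU}(H)$ is monochromatic.

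For Ramsey's theorem the complexity of solutions is well understood. For $n\ge2$, every computable coloring of $n$-tuples has an infinite $\Pi^0_n$ homogeneous set, and some have no infinite $\Sigma^0_n$ one [J]. Hummel and Jockusch [HJ] studied the *$n$-r-cohesive* sets, which are almost homogeneous for all computable 2-colorings of $n$-tuples. They proved that such a set $C$ satisfies $\emptyset^{(n-2)}\le_T C$ and $\emptyset^{(n)}<_T C'$.

For Hindman's theorem the corresponding problem has been open since 1987.

### Previous results

* Blass, Hirst and Simpson [BHS] showed that Hindman's theorem implies $\mathsf{ACA}_0$ and is provable in $\mathsf{ACA}_0^+$. They gave a computable coloring all of whose solutions compute $\emptyset'$. Liu and Patey [LP] record this in 2026 as the only known coding lower bound.
* There are computable colorings with no $\Delta^0_2$ solution [BHS], with no $\Sigma^0_2$ solution (Towsner [T]), and with no $\Pi^0_3$ solution (Liao [L]).
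* No computable coloring forces all its solutions to compute a given non-arithmetical set [LP].

### New results

**Theorem A.** There is a uniformly computable sequence of colorings $c_e:\mathrm{FIN}\to\{0,1\}$ such that every solution to $c_e$ has color $1$ if $e\in\emptyset^{(4)}$, and color $0$ if $e\notin\emptyset^{(4)}$.

A function $g$ is *diagonally noncomputable (DNC) relative to $Z$* if $g(x)\ne\varphi_x^Z(x)$ whenever the right side is defined.

**Theorem B.** There is a computable 2-coloring each of whose solutions computes a function that is DNC relative to $\emptyset^{(4)}$. In particular, it has no $\Sigma^0_5$ solution.

**Theorem C.** There is a computable 4-coloring each of whose solutions computes $\emptyset''$.

All three theorems hold for sums as well as unions. By Theorem B and [J], Hindman's theorem is not computably reducible to Ramsey's theorem for 4-tuples.

Towsner's proof [T] of Hindman's theorem rests on the following notion. A *full-match* for a coloring $f$ consists of a finite set $F\subseteq\mathrm{FIN}$ and a block sequence $X$ lying above it, such that for every $b\in\mathrm{FU}(X)$ some $a\in F$ satisfies
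$$f(a)=f(b)=f(a\cup b).$$
If computable colorings always had computable full-matches, they would always have arithmetical solutions (see [L]). Liu and Patey [LP] describe the existence of computable full-matches as an open question "of central importance to the computable analysis of Hindman's theorem". The answer is negative.

**Corollary D.** Some computable finite coloring has no computable full-match.

The *iterated Hindman theorem* says that for any sequence $(f_k)$ of finite colorings there is a block sequence $H$ such that each $f_k$ is constant on $\mathrm{FU}(\{h_k,h_{k+1},\dots\})$. The *Auslander–Ellis theorem* says that every point of a compact dynamical system is proximal to a uniformly recurrent point. By analogy with [HJ], call a block sequence *FU-cohesive* if every computable 2-coloring is solved by one of its tails.

**Corollary E.**

1. Some computable instance of the iterated Hindman theorem has only solutions that compute $\emptyset^{(4)}$ and have PA degree relative to it.
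2. There is a computable point $x$ of the shift on $(2^{\mathbb N})^{\mathbb N}$ such that every uniformly recurrent point $y$ proximal to $x$ has $y(0)=\emptyset^{(4)}$.
3. If $H$ is FU-cohesive, then $\emptyset''\le_T H$ and $\emptyset^{(4)}<_T H'$.

The bounds in (3) are those that Hummel and Jockusch obtained for 4-r-cohesive sets.

We do not decide whether Hindman's theorem is provable in $\mathsf{ACA}_0$, or whether every computable coloring has an arithmetical solution.

There are two new ingredients. The first is a transfer lemma (Section 3), which lets a computable coloring run a $\emptyset'$-computable process, at the price of uncontrolled translations of its states. It starts from the gap counting of [BHS]. The second is a nonlinear process that decides a complete $\Sigma^0_3(\emptyset')$ question in spite of these translations (Section 5).

## 2. Conventions

A block sequence $H'$ *refines* $H$ if $H'\subseteq\mathrm{FU}(H)$. "For far $b$" means "for all $b$ with $\min b$ sufficiently large". We use the iterated Hindman theorem [BHS] in the following form, with no effectivity claimed.

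**Fact 1.** Given a block sequence $H$ and countably many finite colorings, there is a refinement $H'$ of $H$ such that each coloring is constant for far $b\in\mathrm{FU}(H')$.

Identify $a\in\mathrm{FIN}$ with the integer $\sum_{n\in a}2^n$. Among any $2^k$ integers, some nonempty subfamily has sum divisible by $2^k$. Applying this repeatedly gives the following standard fact, which transfers our results from unions to sums.

**Fact 2.** Every infinite set $Y$ of positive integers computes a block sequence $H$ with $\mathrm{FU}(H)\subseteq\mathrm{FS}(Y)$.

Let $K=\emptyset'$, with a computable increasing enumeration $(K_s)$. We write $D|n$ for the restriction of a set or sequence $D$ to $[0,n)$.

## 3. The transfer lemma

A *machine* consists of a computable sequence of finite abelian groups $G_n$, together with maps
$$\Phi^\sigma_{m,n}:G_n\to G_m\quad(m<n),\qquad o^\sigma_n:G_n\to\mathbb Z_2,$$
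defined for all $\sigma\subseteq[0,n)$ and computable uniformly in $m,n,\sigma$. The maps need not be homomorphisms. When $\sigma=K|n$ we omit the superscript.

A *route* is a sequence $n_1<\dots<n_k$, with $k\ge1$, together with elements $t_j\in G_{n_j}$. It defines a map $T:G_{n_k}\to G_{n_1}$ by $T(w)=w_1$, where
$$w_k=t_k+w,\qquad w_j=t_j+\Phi_{n_j,n_{j+1}}(w_{j+1})\quad(j<k).$$

**Lemma 3.** From a machine one can uniformly compute colorings $p,c:\mathrm{FIN}\to\mathbb Z_2$ with the following property. Suppose $H$ is a solution to both, with $c$-color $\gamma$. Then $K\le_T H$. Moreover, there are elements $z_m\in G_m$ for $m\in\mathbb N$, and for each $a\in\mathrm{FU}(H)$ a route with first index $\min a$, last index $\ell(a)\le\max a$ and map $T_a$, such that:

**(T1)** For every $M$ there are arbitrarily large $n>M$ and $w\in G_n$ with $o_n(w)=\gamma$ and $\Phi_{m,n}(w)=z_m$ for all $m\le M$.

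**(T2)** For every $a\in\mathrm{FU}(H)$,
$$o_{\min a}\big(T_a(z_{\ell(a)})\big)=o_{\min a}\big(T_a(0)\big).$$

**(T3)** For every $m$ there are $a\in\mathrm{FU}(H)$, with $\min a>m$ arbitrarily large, such that
$$\Phi_{m,\min a}\big(T_a(z_{\ell(a)})\big)=\Phi_{m,\min a}\big(T_a(0)\big).$$

The difficulty is that a computable coloring sees only an approximation to $K$, which may be wrong on the last part of a finite set. We cut sets into segments and give each segment the value it would have if it stood alone. Any error made on the last segment of $a$ is then repeated exactly inside $a\cup b$.

*Proof.* **Step 1: the colorings.** A *gap* of $a$ is a pair $x<y$ of consecutive elements of $a$. It is *long* if $K_y|x=K|x$. It *looks long in $a$* if $K_y|x=K_{\max a}|x$. Since the enumeration is increasing, we have:

$(*)$ If $(x,y)$ is a long gap of $a$, then $K_{\max a}|x=K|x$. Hence this gap, and each earlier gap, looks long in $a$ if and only if it is long.

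Cutting $a$ at its long gaps divides it into *clusters*. Let $\nu(a)$ be the number of clusters. Let $N(a)$ be one more than the number of gaps that look long in $a$. The function $N$ is computable. Put $p(a)=N(a)\bmod 2$.

For $i\in\mathbb Z_2$, an *$i$-cut* of $a$ is a splitting $a=s\cup r$, with $s<r$, at a gap that looks long in $a$, such that $p(r)=i$. Define $X_i(a)\in G_{\min a}$ by recursion on $|a|$. If $a$ has no $i$-cut, put $X_i(a)=0$. Otherwise take its leftmost $i$-cut $a=s\cup r$ and put
$$X_i(a)=X_i(s)+\Phi^{\sigma}_{\min a,\min r}\big(X_i(r)\big),\qquad \sigma=K_{\max a}|\min r. \tag{1}$$
Finally put
$$c(a)=o^{\tau}_{\min a}\big(X_{p(a)}(a)\big),\qquad \tau=K_{\max a}|\min a.$$
These definitions are computable, uniformly in the machine.

**Step 2: gaps in a solution.** Let $H$ be a solution to $p$ and $c$, with colors $i$ and $\gamma$, and write $X=X_i$. Fix $a\in\mathrm{FU}(H)$. For far $b\in\mathrm{FU}(H)$ the gap between $a$ and $b$ is long, so $(*)$ gives
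$$N(a\cup b)=\nu(a)+N(b).$$
Thus $\nu(a)$ is even for every $a\in\mathrm{FU}(H)$.

Now let $a<b$ be any members of $\mathrm{FU}(H)$. If the gap between them were not long, then $\nu(a\cup b)=\nu(a)+\nu(b)-1$ would be odd. So it is long. In particular $K|\max h_j=K_{\min h_{j+1}}|\max h_j$ for all $j$, and $K\le_T H$.

Each $a\in\mathrm{FU}(H)$ has at least two clusters, and so has a long gap. By $(*)$,
$$c(a)=o_{\min a}(X(a)). \tag{2}$$

**Step 3: the routes.** Let $a\in\mathrm{FU}(H)$ have clusters $C_1<\dots<C_{2k}$. Put
$$s_j=C_{2j-1}\cup C_{2j},\qquad n_j=\min s_j,\qquad t_j=X(s_j).$$
This is the route of $a$, and $\ell(a)=n_k$. We claim that for every $b>a$ in $\mathrm{FU}(H)$,
$$X(a)=T_a(0),\qquad X(a\cup b)=T_a\big(\Phi_{\ell(a),\min b}(X(b))\big). \tag{3}$$

Let $d$ be either $a$ or $a\cup b$, and put $d_j=d\cap[n_j,\infty)$. Then $\max d_j=\max d$, so $(*)$ gives $N(d_j)=N(d)-2(j-1)$. Hence $p(d_j)=i$.

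Suppose $d_j\neq s_j$. By $(*)$, the first two gaps that look long in $d_j$ are those following $C_{2j-1}$ and $C_{2j}$. The parts of $d_j$ to their right have $p$-values $i+1$ and $i$, respectively. So the leftmost $i$-cut of $d_j$ splits off exactly $s_j$. The remainder is $d_{j+1}$ if $j<k$, and $b$ if $j=k$. In both cases it contains a long gap, so the oracle $\sigma$ in (1) is correct. Therefore
$$X(d_j)=t_j+\Phi_{n_j,n_{j+1}}(X(d_{j+1}))\qquad(j<k).$$
If $d=a$, then $X(d_k)=X(s_k)=t_k$. If $d=a\cup b$, then $X(d_k)=t_k+\Phi_{n_k,\min b}(X(b))$. This proves (3).

**Step 4: the limits.** For $\min b>m$, put $y_m(b)=\Phi_{m,\min b}(X(b))\in G_m$. By Fact 1 there is a refinement $H'$ of $H$ such that each $y_m$ takes a constant value $z_m$ for far $b\in\mathrm{FU}(H')$.

For (T1), take a far $b\in\mathrm{FU}(H')$, put $n=\min b$ and $w=X(b)$, and use (2).

For any $a\in\mathrm{FU}(H)$ and far $b\in\mathrm{FU}(H')$, equation (3) gives $X(a\cup b)=T_a(z_{\ell(a)})$. So (T2) follows from (2) and $c(a\cup b)=c(a)$. If $a$ is itself a far element of $\mathrm{FU}(H')$, then $y_m(a\cup b)=y_m(a)$, which is (T3). ∎

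In the applications we describe a machine only for the correct oracle $K|n$. The same bounded computations, with $\sigma$ in place of $K|n$, define it for every $\sigma$.

## 4. Proof of Theorem C

Let $L=K'$. Let $L_n$ be the set of $e<n$ such that $\varphi_e^K(e)$ halts within $n$ steps and queries only numbers below $n$. The sets $L_n$ increase to $L$, and $L_n$ is computed from $K|n$.

Let $G_n=\mathbb Z_2^n$. For $D\subseteq\mathbb N$, let $u_m(D)\in G_m$ be the unit vector at position $\min D$ if $D|m\neq\emptyset$, and $0$ otherwise. Define a machine by
$$\Phi_{m,n}(w)=w|m+u_m(L_n\setminus L_m),\qquad o_n(w)=\sum_{j<n}w(j).$$
For every route,
$$T(w)-T(0)=w|n_1. \tag{4}$$

Let $H$ be a solution to the 4-coloring $(p,c)$ given by Lemma 3. Apply (T1) with $n$ so large that $L_n|M=L|M$. Then $z_m=w|m+u_m(L\setminus L_m)$ for all $m\le M$. Since $M$ is arbitrary, there is a single $\zeta\in\mathbb Z_2^{\mathbb N}$ with
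$$z_m=\zeta|m+u_m(L\setminus L_m)\qquad\text{for all }m.$$

Fix $m$. By (T3) and (4), $z_\ell|m=0$ for arbitrarily large $\ell$. For large $\ell$ we also have $L_\ell|m=L|m$, and hence $z_\ell|m=\zeta|m$. So $\zeta=0$, and $z_\ell=u_\ell(L\setminus L_\ell)$ for every $\ell$.

Now let $a\in H$. By (T2) and (4), the coordinates of $z_{\ell(a)}|\min a$ sum to zero. This vector has at most one nonzero coordinate, so it is zero. Thus $L\setminus L_{\ell(a)}$ has no element below $\min a$. Since $\ell(a)\le\max a$,
$$L|\min a=L_{\max a}|\min a.$$
Hence $L\le_T H\oplus K$. Lemma 3 gives $K\le_T H$, so $\emptyset''\le_T H$. ∎

## 5. Proof of Theorem A

### 5.1 A finite operation

Let $V=\mathbb Z_3\times\mathbb Z_2$, and let $\chi:V\to\mathbb Z_2$ be the second projection. Let $I=V\times\mathbb Z_2$, and put
$$E=\{(h,\delta,\lambda)\in I:\ \delta=1,\ \text{ or }\ (\lambda=0\text{ and }h\ne0)\}.$$
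Then $0\notin E$. Also $(v,0)\in E$ whenever $v\ne0$, and $(v,1)\in E$ whenever $\chi(v)=1$.

**Lemma 4.** There is a map $\psi:V\times I\to V$ such that:

(a) $\psi(v,0)=v$;

(b) for each $x$, the map $v\mapsto\psi(v,x)$ is injective;

(c) if $x-x'\in E$, then $\psi(v,x)\ne\psi(v,x')$;

(d) if $x+(v,1)=0$, then $\chi(\psi(v,x))=1$.

*Proof.* For $v=(\alpha,\varepsilon)$ and $x=(h,\delta,\lambda)$, define $t\in\mathbb Z_3$ by
$$t=\begin{cases}h&\text{if }\lambda=0,\\ h+\alpha+1&\text{if }\lambda=1.\end{cases}$$
Put
$$\psi(v,x)=\big(\alpha+t,\ \varepsilon+\delta+[t=1]\big),$$
where $[t=1]\in\mathbb Z_2$ is the truth value of $t=1$.

(a) If $x=0$, then $t=0$ and $\delta=0$.

(b) The first coordinate is $\alpha+h$ or $2\alpha+h+1$, according to $\lambda$. For fixed $x$ it determines $\alpha$, and hence $t$. The second coordinate then determines $\varepsilon$.

(c) Suppose the two values are equal. Then $t=t'$, and so $\delta=\delta'$. Since $x-x'\in E$, it follows that $\lambda=\lambda'$ and $h\ne h'$. But then $t\ne t'$.

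(d) Here $x=(-\alpha,\varepsilon,1)$. So $t=1$, and the second coordinate is $\varepsilon+\varepsilon+1=1$. ∎

### 5.2 The machine

The index set of cofinite $K$-c.e. sets is $\Sigma^0_4$-complete, by the relativized $\Sigma^0_3$-completeness of cofiniteness [S, Chapter IV]. So, uniformly in $e$, there is a $K$-c.e. set $W$ such that
$$A=\{0\}\cup(\mathbb N\setminus W)$$
is finite if and only if $e\in\emptyset^{(4)}$.

Let $W[n]$ be the part of $W$ enumerated within $n$ steps using only queries below $n$. Put $A_n=\{0\}\cup([0,n]\setminus W[n])$, which is computed from $K|n$. For $m<n$,
$$A\cap[0,m]\ \subseteq\ A_n\cap[0,m]\ \subseteq\ A_m,$$
and for fixed $m$ the first inclusion is an equality when $n$ is large.

Let $G_n=I^{n+1}$, with coordinates $0,\dots,n$. For $w\in G_n$, define elements $v_j(w)\in V$ by downward recursion:
$$v_{n+1}(w)=0,\qquad v_j(w)=\begin{cases}\psi\big(v_{j+1}(w),w(j)\big)&\text{if }j\in A_n,\\ v_{j+1}(w)&\text{otherwise.}\end{cases}$$
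Thus $v_j(w)$ depends only on the coordinates $\ge j$ of $w$. Put $o_n(w)=\chi(v_0(w))$.

For $m<n$, let $q=\max(A_n\cap[0,m])$, and for $j\le m$ put
$$\Phi_{m,n}(w)(j)=\begin{cases}w(j)&\text{if }j<q\text{ and }j\in A_n,\\ w(q)+\big(v_{q+1}(w),1\big)&\text{if }j=q,\\ 0&\text{otherwise.}\end{cases}$$

Call $w,w'\in G_n$ *adjacent* if they differ at exactly one coordinate $j$, where $j\in A_n$ and $w(j)-w'(j)\in E$. If $j\in A$ is not the largest element of $A$, let $j^+$ be the next element of $A$.

**Lemma 5.** Let $m<n$ and $w,w'\in G_n$.

1. If $j\in A$, $j^+$ exists and $j^+\le m$, then $\Phi_{m,n}(w)(j)=w(j)$.
2. Suppose $j\in A$, $j\le m$, and $w,w'$ agree above $j$. Then their images under $\Phi_{m,n}$ agree above $j$, and the difference of the images at $j$ is $w(j)-w'(j)$.
3. If $w,w'$ are adjacent, so are their images under $\Phi_{m,n}$.

*Proof.* In (1) we have $j\in A_n$ and $j<j^+\le q$. In (2) we have $j\in A_n$ and $j\le q$, so $v_{q+1}(w)=v_{q+1}(w')$. Both claims now follow from the definition of $\Phi_{m,n}$.

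For (3), let $j$ be the coordinate where $w$ and $w'$ differ. If $j\le q$, then $v_{q+1}(w)=v_{q+1}(w')$. The images differ only at $j$, by the same element of $E$, and $j\in A_n\cap[0,m]\subseteq A_m$.

If $j>q$, then $v_j(w)\ne v_j(w')$ by Lemma 4(c). Repeated use of Lemma 4(b) gives $v_{q+1}(w)\ne v_{q+1}(w')$. So the images differ only at $q\in A_m$, and their difference there is $(v_{q+1}(w)-v_{q+1}(w'),0)\in E$. ∎

Translations do not change differences. Hence what Lemma 5 says about differences also holds along routes, whatever the elements $t_j$ are.

### 5.3 The color of a solution

Let $p$ and $c_e=c$ be the colorings that Lemma 3 gives for this machine. Let $H$ be a solution to $c_e$, with color $\gamma$. Refining $H$ does not change $\gamma$, so we may assume that $H$ is also a solution to $p$. Take $(z_m)$ from Lemma 3.

We first show:
$$\text{if } j\in A \text{ and } j^+ \text{ exists, then } z_m(j)=0 \text{ for all } m\ge j^+. \tag{5}$$
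By (T1) and Lemma 5(1), the value $z_m(j)$ is the same for all $m\ge j^+$. Apply (T3) with $m=j^+$. By Lemma 5(1), the difference of its two sides at coordinate $j$ is $z_{\ell(a)}(j)$. So the common value is $0$.

**Case 1: $A$ is finite.** Let $q=\max A$. Given $M\ge q$, take $n,w$ from (T1) with $n$ so large that $A_n\cap[0,M]=A$. For $q\le m\le M$, the vector $z_m$ vanishes above $q$, and
$$z_m(q)=w(q)+\big(v_{q+1}(w),1\big). \tag{6}$$
Since $M$ is arbitrary, all $z_m$ with $m\ge q$ vanish above $q$ and have the same value at $q$.

Apply (T3) with $m=q$. The vectors $z_{\ell(a)}$ and $0$ agree above $q$. By Lemma 5(2), the difference of the two sides of (T3) at $q$ is $z_{\ell(a)}(q)$. So the value in (6) is $0$.

Lemma 4(d) now gives $\chi(v_q(w))=1$. For $j\in A$ with $j<q$, we have $w(j)=z_q(j)=0$ by Lemma 5(1) and (5). So $v_0(w)=v_q(w)$ by Lemma 4(a), and $\gamma=o_n(w)=1$.

**Case 2: $A$ is infinite.** Suppose that $\gamma=1$. We show that $z_\ell$ is adjacent to $0$ for every $\ell$.

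Let $q=\max(A\cap[0,\ell])$ and $M=q^+>\ell$. Take $n,w$ from (T1) with $n$ so large that $A_n\cap[0,M]=A\cap[0,M]$. For every $j\in A$ with $j\le q$, we have $w(j)=z_M(j)=0$ by Lemma 5(1) and (5). By Lemma 4(a), $v_{q+1}(w)=v_0(w)$, and so $\chi(v_{q+1}(w))=\gamma=1$.

Therefore $z_\ell=\Phi_{\ell,n}(w)$ has exactly one nonzero coordinate. It is at $q\in A_\ell$ and has value $(v_{q+1}(w),1)\in E$. Thus $z_\ell$ is adjacent to $0$.

By Lemma 5(3), the two sides of (T3) are then adjacent, and in particular unequal. This contradiction shows that $\gamma=0$.

Hence $\gamma=1$ exactly when $A$ is finite, that is, when $e\in\emptyset^{(4)}$. ∎

## 6. Proof of Theorem B

Write $Z=\emptyset^{(4)}$. For $b\in\mathrm{FIN}$, let
$$Z_b=\{e<\min b: c_e(b)=1\}.$$
Fact 1 and Theorem A give the following.

**Lemma 6.** For every block sequence $H$ and every $M$, there are $b\in\mathrm{FU}(H)$ with $\min b$ arbitrarily large and $Z_b|M=Z|M$.

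The next lemma is Liao's method of request functions [L]. We include a proof.

**Lemma 7.** Let $R(n,b)\in\mathrm{FIN}$ be computable, defined for $n<\min b$, with $\max R(n,b)=n$. Then there is a computable $f:\mathrm{FIN}\to\mathbb Z_2$ such that $f(R(n,b)\cup b)\ne f(b)$ whenever $n<\min b$.

*Proof.* Write $s_{>m}=s\cap(m,\infty)$. By recursion on $n$, simultaneously for all $b$ with $\min b>n$, define in $\mathbb Z_2$
$$\rho(n,b)=1+\sum_{m\in R(n,b),\ m<n}\rho\big(m,(R(n,b)\cup b)_{>m}\big).$$
Put
$$f(s)=\sum_{m\in s,\ m<\max s}\rho(m,s_{>m}).$$
Then $f(R(n,b)\cup b)-f(b)$ is the sum of the terms indexed by $m\in R(n,b)$. This sum is $1$ by the definition of $\rho(n,b)$. ∎

We choose $R$ by Jockusch's diagonalization [J], and extract effective immunity from it as Hummel and Jockusch do for pairs [HJ].

Let $W_e^D$ be the $e$-th $D$-c.e. subset of $\mathrm{FIN}$. Given $b$, consider each $e<\min b$ in increasing order, and enumerate $W_e^{Z_b}$ for $\min b$ steps. Suppose at least $e+1$ sets appear, and the first $e+1$ have distinct maxima. Then $e$ *chooses* the first of these whose maximum differs from the maxima of all sets chosen so far. Such a set exists, because at most $e$ sets have been chosen. Otherwise $e$ chooses nothing.

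For $n<\min b$, let $R(n,b)$ be the chosen set with maximum $n$ if there is one, and $\{n\}$ otherwise. Let $f$ be given by Lemma 7, and let $H$ be a solution to $f$. We claim that
$$W_e^Z\subseteq H\ \Longrightarrow\ |W_e^Z|\le e. \tag{7}$$

Suppose not. The first $e+1$ elements of $W_e^Z$ lie in $H$, so they have distinct maxima. By Lemma 6, take $b\in\mathrm{FU}(H)$ above all of them, with $\min b>e$, such that the first $\min b$ steps with oracle $Z_b$ reproduce their enumeration. For this $b$, the index $e$ chooses some $a\in H$ with $a<b$. Then $R(\max a,b)=a$, so $f(a\cup b)\ne f(b)$. This contradicts the choice of $H$ and proves (7).

Take a computable function $r$ such that $W^Z_{r(x)}$ is the finite subset of $\mathrm{FIN}$ with canonical code $\varphi_x^Z(x)$, whenever this value is defined. Let $g(x)$ be the code of the first $r(x)+1$ elements of $H$. Then $g\le_T H$, and $g$ is DNC relative to $Z$ by (7). By Fact 2, every solution for sums also computes such a function.

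Finally, an infinite $\Sigma^0_5$ set has an infinite $Z$-computable subset, and an infinite subset of a solution is a solution. No $Z$-computable function is DNC relative to $Z$. So there is no $\Sigma^0_5$ solution, for either unions or sums. ∎

## 7. The corollaries

*Proof of Corollary D.* Suppose every computable finite coloring has a computable full-match. For a computable block sequence $X$, the structure $\mathrm{FU}(X)$ is computably isomorphic to $\mathrm{FIN}$. So the assumption also applies to computable colorings of $\mathrm{FU}(X)$. We carry out Towsner's iteration [T].

Let $f_0$ be the coloring of Theorem B, and let $X_0$ be the sequence of singletons. Given a computable $X_n$ and a computable finite coloring $f_n$ of $\mathrm{FU}(X_n)$, take a computable full-match $(F_n,X_{n+1})$ for $f_n$ inside $\mathrm{FU}(X_n)$. For $b\in\mathrm{FU}(X_{n+1})$, put $f_{n+1}(b)=(f_n(b),a)$, where $a$ is the first member of $F_n$ with
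$$f_n(a)=f_n(b)=f_n(a\cup b).$$
The required properties of $F_n$ and of an index for $X_{n+1}$ are $\Pi^0_2$. So the whole sequence can be found computably in $\emptyset''$.

If $f_n(b)=(i,a_0,\dots,a_{n-1})$, then all nonempty unions of $a_0,\dots,a_{n-1},b$ have $f_0$-color $i$. This is trivial for $n=0$. For $n+1$, apply the statement for $n$ to each of $a_n$, $b$ and $a_n\cup b$.

Hence the tree of sequences $(a_0,\dots,a_{n-1})\in\prod_{j<n}F_j$ with $f_0$-monochromatic unions is infinite. It is $\emptyset''$-computable and $\emptyset''$-computably bounded, so it has a $\emptyset'''$-computable path. This path is a solution to $f_0$, contradicting Theorem B. ∎

*Proof of Corollary E.* Put $d_e(b)=1$ if $\varphi_e^{Z_b}(e)$ outputs $0$ within $\min b$ steps, and $d_e(b)=0$ otherwise. By Lemma 6, if $\varphi_e^Z(e)$ is defined, then the color of every solution to $d_e$ differs from it.

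(1) A solution to the iterated theorem for $c_0,d_0,c_1,d_1,\dots$ computes the sequence of its eventual colors. It therefore computes $Z$ and a $\{0,1\}$-valued function that is DNC relative to $Z$. So it has PA degree relative to $Z$.

(2) Put $x(n)(e)=c_e(n)$ for $n\ge1$, and $x(0)(e)=0$. Let $S$ be the shift. We use Furstenberg's theorem [F, Chapter 8]: if $y$ is uniformly recurrent and proximal to $x$, and $U$ is a neighborhood of $y$, then $\{n:S^nx\in U\}$ contains $\mathrm{FS}(Y)$ for some infinite $Y$. Take $U=\{y':y'(0)(e)=y(0)(e)\}$. Then $c_e$ has constant value $y(0)(e)$ on $\mathrm{FS}(Y)$. Fact 2 and Theorem A give $y(0)(e)=Z(e)$.

(3) Some tail of $H$ solves both coordinates of the coloring in Theorem C, so $\emptyset''\le_T H$. Uniformly in $e$, the oracle $H'$ finds tails of $H$ that solve $c_e$ and $d_e$, and reads their colors. So $H'$ computes $Z$ and a function that is DNC relative to $Z$. Hence $Z<_T H'$. ∎

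## 8. What remains open

If Theorem A held with $\emptyset^{(n)}$ in place of $\emptyset^{(4)}$, uniformly in $n$, then the argument of Section 6 would give a computable coloring with no arithmetical solution. Our proof does not iterate as it stands. The recursion (1) carries the approximation $K_{\max a}$ unchanged from the right end of a set to its left end, whereas the whole state of a machine must tolerate arbitrary translations. We do not know whether Theorem A holds for $\emptyset^{(5)}$, or Theorem C for $\emptyset'''$.
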